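# On the semisimplicity of higher direct images of convergent isocrystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an algebraic extension of $\mathbb F_p$. For morphisms of smooth projective $k$-varieties, we prove that inverse images and smooth higher direct images of semisimple convergent isocrystals are semisimple, and that the decomposition theorem holds for smooth morphisms. We assume neither a Frobenius structure nor a lifting to characteristic zero. The main step is a density theorem: Frobenius-periodic points are Zariski dense in the closure of the Frobenius orbit of any convergent isocrystal.

**Contents.** 1. Introduction. 2. Preliminary. 3. Cohomological dimension and periodic points. 4. Decay of sections. 5. Annihilators of top cohomology. 6. Density of periodic points. 7. A proper family of isocrystals. 8. Higher direct images of a semisimple isocrystal.

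## 1. Introduction

**1.1.** Let $k$ be a perfect field of characteristic $p>0$. Xu proved that the higher direct images of a convergent isocrystal under a smooth proper morphism of $k$-varieties are convergent isocrystals ([Xu] 1.9). His theorem needs no Frobenius structure.

Over $\mathbb C$, the corresponding statement for flat bundles is completed by Simpson's theorem [Si1]: on projective manifolds, inverse images and smooth direct images preserve semisimplicity, and hard Lefschetz holds. This is the smooth case of Kashiwara's conjecture. Its $\ell$-adic analogue in characteristic $p$ is discussed in [Dr, EK1].

**1.2.** For isocrystals, two cases were available. If the varieties and the morphism lift to characteristic zero, one can apply Simpson's theorem. If the isocrystal has a Frobenius structure over a finite field, one can use weights [Ke1, Ab, AC, Ca]. A general convergent isocrystal falls under neither case. Our main result removes both hypotheses.

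**Theorem 1.3** (8.4). *Let $X,X',Y$ be smooth projective $k$-varieties, $g:X'\to X$ a morphism, $f:X\to Y$ a smooth morphism of relative dimension $d$, and $\eta$ the class of an ample line bundle on $X$. Suppose that these data are defined over a finite subfield of $k$, which is automatic if $k$ is algebraic over $\mathbb F_p$. Let $E$ be a semisimple convergent isocrystal on $X$.*

1. *The convergent isocrystal $g^*E$ is semisimple.*
2. *Each $R^if_*E$ is semisimple.*
3. *The maps $\eta^i:R^{d-i}f_*E\to R^{d+i}f_*E$ are isomorphisms, and $Rf_*E\simeq\bigoplus_iR^if_*E[-i]$.*

Properness of $Y$ cannot be dropped, as the slope filtration of a non-isotrivial family of ordinary elliptic curves shows. We do not treat singular fibres, or varieties that are not defined over a finite field.

**1.4.** Following a proposal of Deligne [De2], Abe and Yu [AY] realized Frobenius pullback as an analytic self-map of an open part of the de Rham moduli space of a liftable variety, and counted its periodic points. Theirs is the work closest to ours. We deduce 1.3 from the following statement about such maps. Its hypotheses hold for Frobenius on a quasi-compact part of the moduli space of a curve, up to a harmless twist of the polarization (6.5, 7.3).

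**Theorem 1.5** (6.4). *Let $(\mathfrak M,L,F)$ be a polarized system (2.3) in which $F$ is an open immersion and the fixed schemes of all $F^n$ are finite and reduced. Let $S$ be a set of points with $F(S)=S$. Then the periodic points in the Zariski closure of $S$ are Zariski dense in it.*

This is a $p$-adic counterpart of the strong density conjecture of Esnault and Kerz [EK2]. The plan of deducing semisimplicity and hard Lefschetz from density is due to them and to Drinfeld [EK1, EK2, Dr]. For polarized endomorphisms of projective varieties, Fakhruddin deduced density from Hrushovski's theorem [Fa].

**1.6.** An orbit need not return near its starting point, so we cannot approximate it by periodic orbits. We argue with the coherent cohomological dimension of its closure $Z$.

Section 2 fixes conventions. Section 3 adapts a trace argument of Monsky [Mo] to show that the closure of the periodic points has the same cohomological dimension as $Z$. Sections 4–6 show that no proper invariant subspace does. They follow the pattern of a transcendence proof: Siegel's lemma produces an auxiliary section, a $p$-adic form of Siu's theorem [Siu] controls its Frobenius pullbacks, and differentiation gives a contradiction.

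Section 7 parametrizes the irreducible isocrystals on a variety that need not lift by a space proper over the moduli space of a curve. Section 8 proves 1.3.

## 2. Preliminary

**2.1.** Let $K$ be a complete discretely valued field of characteristic zero, with perfect residue field of characteristic $p$. We write $\mathcal V$ for its ring of integers, $\pi$ for a uniformizer and $v$ for the valuation with $v(\pi)=1$.

A *model* $\mathfrak Z$ is a separated flat formal $\mathcal V$-scheme of finite type, and $Z$ denotes its generic fibre. Points are $\overline K$-points, and closed means Zariski closed. A *divisorial point* is a Berkovich point in the Shilov boundary of an affinoid subdomain.

Let $\mathcal G$ be coherent on $\mathfrak Z$. A class in $H^i(Z,\mathcal G)$ is *integral* if it comes from $H^i(\mathfrak Z,\mathcal G)$. The *order* $\operatorname{ord}(c)$ is the supremum of the integers $e$ such that $\pi^{-e}c$ is integral. Constants in $O(\cdot)$ depend only on the fixed geometric data.

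**Lemma 2.2.** *Let $\mathfrak Z$ be a model of relative dimension at most $m$, $\eta$ a finite family of sections of a line bundle $\mathcal M$, and $\mathfrak c$ an ideal. Let $s\in H^0(\mathfrak Z,\mathcal N)$ be a product of $m+1$ sections of line bundles, each lying locally in $(\eta)+\mathfrak c$.*

1. *Multiplication by $s$ is zero on the hypercohomology of every twist of the Koszul complex $K(\eta)\otimes\mathcal O/\mathfrak c$.*
2. *If $\mathfrak c=0$ and $\pi^e$ kills $H^i(\mathcal N\otimes\mathcal M^{-i-1})$ for $1\le i\le m$, then $\pi^{me}s\in\sum_i\eta_iH^0(\mathcal N\otimes\mathcal M^{-1})$.*

*Proof.* Each factor kills the cohomology sheaves. The resulting filtration on hypercohomology has at most $m+1$ steps, which gives (1). For (2), place the Koszul complex in degrees $\le0$. By (1), $s$ vanishes in $\mathbb H^0$. The spectral sequence of the terms shows that the kernel of $H^0(\mathcal N)/(\eta)\to\mathbb H^0$ is filtered by subquotients of sums of the listed groups. ∎

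**Definition 2.3.** A *polarized system* $(\mathfrak Z,L,F)$ consists of a model, a line bundle on it and a morphism $F:Z\to Z$, with the following data and conditions.

- (a) The special fibre has a proper morphism $h$ to an affine space, and $L$ is ample on it.
- (b) The image of $F$ specializes into $h^{-1}(0)$.
- (c) An isomorphism $F^*L\simeq L^q$ is given on $Z$, for an integer $q\ge2$.

We may replace $L$ and $F$ by powers. We fix sections $\theta_i$ of $L$ defining an immersion into projective space, and use their pullbacks on finite covers.

A closed subset $Y$ is *invariant* if $F(Y)\subset Y$. With their induced models, the reduced space $Y$ and its normalization are then polarized systems. If $F$ is an open immersion and $Y$ is irreducible, $F$ is again an open immersion on the normalization. Indeed, $F(Y)$ is a union of irreducible components of $Y\cap F(Z)$.

**2.4.** Serre's vanishing and generation theorems lift from the special fibre to $\mathfrak Z$. Let $\mathcal I$ be an ideal generated by sections $y_i$ of $L^c$. Applied to its Rees algebra, these theorems show that for $d\ge cj+O(1)$ the sheaf $\mathcal I^jL^d$ is acyclic. They also show that its sections are integral combinations of the monomials of degree $j$ in the $y_i$.

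Suppose that $F^*\mathcal I\subset\mathcal I$ on $Z$, and let $\mathcal G$ be $\mathcal I^j$ or $\mathcal O/\mathcal I^j$. For $c\in H^i(Z,\mathcal G\otimes L^d)$ we have
$$\operatorname{ord}(F^*c)\ge\operatorname{ord}(c)-O(|d|+j+1).\tag{2.4.1}$$
To see this, choose an admissible blow-up $\beta:\mathfrak Z'\to\mathfrak Z$ on which $F$ has a model $\phi$. The lattices $\phi^*L$ and $\beta^*L^q$ differ by a bounded power of $\pi$, and such a power carries $\phi^*\mathcal I$ into $\mathcal I\mathcal O_{\mathfrak Z'}$. By coherence over the Rees algebra, one power of $\pi$ kills the cones of $\mathcal I^j\to R\beta_*(\mathcal I^j\mathcal O_{\mathfrak Z'})$ for all $j$.

By (b), $F(Z)$ is relatively compact in $Z$. Hence $F^*$ is represented on Čech complexes by a compact map. Here we use that quasi-isomorphisms of bounded complexes of Banach spaces over $K$ are homotopy equivalences. We refer to [Se] for compact operators and their traces.

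## 3. Cohomological dimension and periodic points

**3.1.** Let $(\mathfrak Z,L,F)$ be a nonempty reduced polarized system of dimension $m$. Let $a=\operatorname{cd}Z$ be the largest degree in which a coherent sheaf on $Z$ has nonzero cohomology, and put $\operatorname{cd}\emptyset=-1$. The functor $H^a(Z,-)$ is right exact. As for schemes ([Ha] 1.1), cd is the maximum over irreducible components and is unchanged by finite surjections.

**Lemma 3.2.** *There are an integer $t_0\ge m+2$ and a column $w$ of classes in $H^a(Z,L^{-t_0})$ with the following property. Put $w_n=F^{n*}w$. Let $\mathcal G$ be coherent on $\mathfrak Z$, with $\mathcal G\otimes L^d$ acyclic for $d\ge q^n$. Then every integral class in $H^a(Z,\mathcal G)$ equals $zw_n$ for a row $z$ of sections of $\mathcal G\otimes L^{t_0q^n}$ with $\operatorname{ord}z\ge-O(q^n)$. The constant is independent of $\mathcal G$.*

*Proof.* The Koszul complex $\mathcal O\to K^1\to K^2\to\cdots$ of $\theta$ is exact. Let $\mathcal K$ be the dual of $\ker(K^{a+1}\to K^{a+2})$, and let $u\in H^a(Z,\mathcal K)$ be the class of the truncated complex. The bundle $\mathcal K$ is a quotient of $(K^{a+1})^\vee$, hence of a sum of copies of $L^{-t_0}$. By right exactness, $u$ lifts to a column $w$.

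Multiply $F^{n*}\theta$ by $\pi^{O(q^n)}$ to obtain an integral family $\eta$. The terms of $\mathcal G\otimes K^{\ge1}(\eta)$ are acyclic. So the boundary of an integral class $c$ in $\mathbb H^{a+1}(\mathcal G\otimes K^{\ge1}(\eta))$ is represented by an integral cycle in $H^0(\mathcal G\otimes K^{a+1}(\eta))$.

On $Z$, after undoing the scaling, this cycle is a morphism $F^{n*}\mathcal K\to\mathcal G$ sending $F^{n*}u$ to $\pm c$. Compose it with the pullback of the chosen surjection and use (2.4.1). ∎

**Corollary 3.3.**

1. *Let $Z'\to Z$ be a finite morphism of polarized systems with $\operatorname{cd}Z'=a$. Then $\operatorname{ord}(w|_{Z'})<\infty$.*
2. *Let $Y_1,Y_2\subset Z$ be closed. Suppose that $Y_2$ is invariant under a power of $F$, that some $F^n$ maps $Y_1$ into $Y_2$, and that $\operatorname{cd}Y_2<a$. Then $\operatorname{cd}Y_1<a$.*

*Proof.* (1) By 3.2, $w|_{Z'}\ne0$, and $w=zw_n$ for some $n\ge1$ and a square matrix $z$. The operator $\Phi=zF^{n*}$ is compact on the Čech complex of $Z'$. That complex is therefore the sum of a finite-dimensional complex and one on which $1-\Phi$ is invertible. The class $w$ lies in the cohomology of the first summand, so it is not a limit of coboundaries.

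(2) We have $w_n|_{Y_1}=0$ for infinitely many $n$. Apply 3.2. ∎

**Proposition 3.4.** *Suppose that the fixed schemes of all $F^n$ are finite and reduced. Then the closure $Y$ of the periodic points satisfies $\operatorname{cd}Y=a$.*

*Proof.* Suppose not, and let $I$ be the ideal of $Y$. Then $w$ lifts to $H^a(Z,IL^{-t_0})$. By 3.2, $w=zw_n$, where the entries of $z$ vanish on $Y$.

Write $\overline H(d)$ for the Hausdorff quotient of $H^a(Z,L^d)$. By 3.3, the compact operator $\Phi=zF^{n*}$ has the eigenvalue $1$ on a sum of copies of $\overline H(-t_0)$. We show that $\operatorname{Tr}\Phi^l=0$ for all large $l$. Then a power of $\Phi$ has Fredholm determinant $1$, which is a contradiction.

Put $G=F^{nl}$. Each entry of $\Phi^l$ is $sG^*$, where $s$ is a sum of products of $l$ sections vanishing on $Y$. The sections
$$\Delta_{ij}=\theta_i\,G^*\theta_j-\theta_j\,G^*\theta_i$$
define the fixed scheme of $G$, so their ideal contains $I$. Since $t_0\ge m+2$, Lemma 2.2 gives $s=\sum g_{ij}\Delta_{ij}$ with global coefficients when $l$ is large.

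The operator $T=g_{ij}G^*:\overline H(1-t_0)\to\overline H(-1-t_0)$ is compact, and
$$\operatorname{Tr}(g_{ij}\Delta_{ij}G^*)=\operatorname{Tr}(\theta_iT\theta_j)-\operatorname{Tr}(\theta_jT\theta_i)=0$$
by cyclicity of the trace. ∎

**Lemma 3.5.** *Let $\mathcal I$ define on $Z$ a reduced invariant subspace with $\operatorname{cd}<a$. If $q^n/j$ exceeds a fixed constant, then $w=zw_n$, where the entries of $z$ are sections of $\mathcal I^jL^{t_0(q^n-1)}$ of order at least $-O(n^2q^n)$.*

*Proof.* The column $w$ lifts to $H^a(Z,\mathcal IL^{-t_0})$. Suppose that it has a lift $w'$ to $H^a(Z,\mathcal I^jL^{-t_0})$ of order at least $-\lambda_j$. By 2.4 and 3.2, $w'=zw_l$ with $q^l=O(j)$. Then $zF^{l*}w'$ lifts $w$ to $H^a(Z,\mathcal I^{2j}L^{-t_0})$. By (2.4.1) we may take
$$\lambda_{2j}=2\lambda_j+O(j\log 2j).$$
Thus $\lambda_j=O(j\log^22j)$. One more application of 3.2 gives the result. ∎

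## 4. Decay of sections

**4.1.** From here to 6.3, $Z$ is irreducible of dimension $m\ge1$, the model $\mathfrak Z$ is normal, and $F$ is an open immersion.

Let $N$ be the connected component of $h^{-1}(0)$ into which $F(Z)$ specializes. Let $J\ni\pi$ be its ideal and $\Omega$ its tube. The tube is connected ([dJ] 7.4.1), and has no boundary because $N$ is proper.

Let $U\subset\Omega$ be an affinoid on which some $\theta_i$ is invertible. A *cell* is the formal fibre of a closed point of the canonical model of such a $U$. Cells form an open covering of the Berkovich space $\Omega$. The ring $R$ of a cell is a complete normal local domain. A system of parameters $(\pi,\rho_1,\dots,\rho_m)$ gives a finite map $\rho$ to the open unit polydisc and a norm $R\to\mathcal V[[T_1,\dots,T_m]]$.

Using $\theta_i$ and a factor $\pi^{O(d)}$, we regard integral sections of $L^d$ as elements of $R$.

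**Lemma 4.2.** *For divisorial points $\xi,\xi'$ of $\Omega$, there is a constant $C$ such that $v_\xi(\sigma)\le C(v_{\xi'}(\sigma)+d)$ for all $d\ge1$ and $\sigma\in H^0(\mathfrak Z,L^d)$.*

*Proof.* Divisorial valuations centred at the maximal ideal of a complete local domain are linearly comparable (Izumi–Rees, [Re]). This treats two points of one cell. In general, join the points by a chain of overlapping cells. ∎

We say that $\sigma\in H^0(\mathfrak Z,L^d)$ has *size* at most $e$ if $1\le d\le e$ and $\operatorname{ord}(F^*\sigma)\le e$. Suppose that $d=O(e)$. By 4.2, $\sigma$ has size $O(e)$ if and only if $v_\xi(\sigma)=O(e)$ at one, or at each, fixed divisorial point of $\Omega$.

This holds if $\sigma$ is not a section of $J^eL^d$. Indeed, $\overline{J^{\,l}}\subset J^{l-O(1)}$, and the Rees valuations of $J$ are divisorial points of $\Omega$.

**4.3.** For a smooth point $y$ of $\Omega$ and an integer $r$, let $B(y,r)$ be the set of points congruent to $y$ modulo $\pi^r$. Let $v_{y,r}$ be the infimum of the valuation on this set. For large $r$, the set is comparable to a coordinate polydisc, up to a bounded shift in $r$.

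Let $\sigma_i$ be sections of size $O(e_i)$, where the integers $e_i$ tend to infinity. Put
$$\nu(y)=\liminf_{r\to\infty}\ \liminf_{i\to\infty}\frac{v_{y,r}(\sigma_i)}{r\,e_i}.$$

The next result is an analogue of Siu's theorem on Lelong numbers. In place of $L^2$ estimates we use the following containment. If $I$ is a radical ideal of pure height $m$ in a regular ring, then
$$I^{(l(s+m))}\subset\big(I^{(s+1)}\big)^l\qquad(l\ge1,\ s\ge0).\tag{4.3.1}$$
In mixed characteristic this is ([Mu] Theorem B), which extends [MS].

**Proposition 4.4.** *For $c>0$, the set $\{\nu\ge c\}\cup\operatorname{Sing}\Omega$ is a nowhere dense closed analytic subset of $\Omega$.*

*Proof.* *The polydisc.* Let $g_i\in\mathcal V[[T]]$ have valuation $O(e_i)$ at a divisorial point $\xi$ of the open polydisc, and define $\nu$ in the same way. Let $\Sigma$ run through the finite Galois-stable subsets of $\{\nu\ge c\}$, with ideals $I_\Sigma$. Fix $0<c'<c$ and $s\ge0$, and put $l_i=\lfloor c'e_i/(s+m)\rfloor$.

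At the points of $\Sigma$, consider the Taylor coefficients of $g_i$ of degree less than $c'e_i$. Their least valuation, divided by $e_i$, tends to infinity. Hermite interpolation at $\Sigma$ loses only $O(e_i)$ in valuation. Hence there are
$$g_i'\in I_\Sigma^{(l_i(s+m))}\subset\big(I_\Sigma^{(s+1)}\big)^{l_i}\quad\text{with}\quad v(g_i-g_i')/e_i\to\infty.$$

Let $y$ lie in the closure of $\{\nu\ge c\}$ in $\operatorname{Spec}\mathcal V[[T]]$, and fix $r$. Elements of $\bigcap_\Sigma I_\Sigma^{(s+1)}$ vanish to order $s+1$ at $y$. By Chevalley's theorem on decreasing families of ideals in a complete local ring, some $\Sigma$ has $v_{y,r}\ge(s+1)r$ on $I_\Sigma^{(s+1)}$. So $v_{y,r}(g_i)\ge l_i(s+1)r$ for large $i$. This gives $\nu(y)\ge c'(s+1)/(s+m)$, and therefore $\nu(y)\ge c$.

If the closure were everything, the intersection would be zero. Chevalley's theorem would then make $v_\xi$ arbitrarily large on $I_\Sigma^{(s+1)}$, contrary to $v_\xi(g_i)=O(e_i)$.

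*A cell.* Let $f_i\in R$ represent $\sigma_i$, and let $Y$ be the closure of $\{\nu\ge c\}$ in $\operatorname{Spec}R$. If $\rho$ has local degree $l$ at a smooth point $y$, then $\mathfrak m_y^l\subset\rho^*\mathfrak m_{\rho(y)}$. Each point of $B(\rho(y),r)$ thus has $l$ preimages, with multiplicity, in $B(y,r/l-O(1))$. So the invariant $\nu$ of the norms at $\rho(y)$ is at least $\nu(y)$. By the first part, $Y\ne\operatorname{Spec}R$.

Let $y\in Y$ be a smooth point of the cell. After a finite extension of $K$, prime avoidance gives a $\rho$ that is étale at $y$, with $\rho(y)=0$ and $\rho^{-1}(0)\cap Y=\{y\}$. Choose $g\in R$ vanishing on $Y$ and at no other point of $\rho^{-1}(0)$. Put
$$f_i'=f_i+\pi^{c_i}g^{\lceil ce_i\rceil}.$$
Here $0\le c_i\le e_i$ is chosen so that the two terms have different valuations above the Gauss points of the balls $B(0,r)$, for all $r\le e_i/\deg\rho$. This excludes at most $e_i$ values of $c_i$.

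The invariant of $(f_i')$ is at least $c$ wherever that of $(f_i)$ is. By the first part, the invariant of its norms is at least $c$ at $0$. Above the Gauss point of $B(0,r)$, the sheets not passing through $y$ contribute $O(e_i)$, uniformly for large $r$. Hence $(f_i')$, and therefore $(f_i)$, has invariant at least $c$ at $y$. This proves the assertion on each cell. ∎

**Proposition 4.5.** *Suppose that the points of $A=\bigcap_nF^n(Z)$ are Zariski dense in $Z$. Fix $d\ge1$. There are constants $C_1$ and $\gamma<1$ with the following property. For every $\sigma\in H^0(\mathfrak Z,L^d)$ of size at most $D$, there is an $n\ge0$ such that, with $o=\operatorname{ord}(F^{n*}\sigma)$,*
$$q^n\le C_1D^\gamma,\qquad o\le C_1D,\qquad \pi^{-o}F^{n*}\sigma\ \text{ has size at most }C_1q^n.$$

*Proof.* For a nonzero section $\sigma$ of $L^t$, $t\ge1$, put $o_i=\operatorname{ord}(F^{i*}\sigma)$. We claim that there are $l\ge2$ and $C$, independent of $\sigma$ and $t$, such that
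$$o_l-o_0\le\tfrac l2(o_1-o_0)+Ct.\tag{4.5.1}$$

Suppose not. For each $i$, take a counterexample with $l=i$, $o_0=0$ and $C$ very large. By (2.4.1), we obtain sections $\sigma_i$ of size $O(e_i)$ whose valuation on $F^i(Z)$ is at least $ie_i/2$. Taking powers, we may assume $e_i\to\infty$.

The inverse of the open immersion $F$ is Lipschitz on the quasi-compact open set $F(Z)$. Hence there is a constant $C'$ with $B(y,C'i)\subset F^i(Z)$ for all $y\in A$ and all $i\geq 1$. On a polydisc, $r\mapsto v_{y,r}$ is concave. So $\nu(y)\ge1/(2C')$ at every smooth point $y\in A$. Since $F(A)=A$, this contradicts 4.4 and the density of $A$.

Now let $t=d$ and $\delta_i=o_{i+1}-o_i$. Apply (4.5.1) to $F^{i*}\sigma$. If $\delta_i\ge4Cdq^i$, there is an $i'$ with $i<i'<i+l$ and $\delta_{i'}\le\frac34\delta_i$. Moreover $o_{i'}-o_i\le O(\delta_i)$ by (2.4.1).

Start at $i=0$ and repeat this step until reaching an index $n$ with $\delta_n<4Cdq^n$. Summing a geometric series gives $o_n\le O(D)$. If $n>0$, the previous index $i$ satisfies $4Cdq^i\le(3/4)^{i/l}D$. This gives the bound on $q^n$. ∎

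## 5. Annihilators of top cohomology

**5.1.** Let $\mathfrak W$ be a model finite over $\mathfrak Z$. The continuous $\mathcal V$-linear derivations of degree zero of $\bigoplus_{d\in\mathbb Z}L^d$ form a coherent sheaf on $\mathfrak W$. We fix finitely many global derivations $\partial_i$, of some degree $c\ge0$, that generate its twist by $L^c$. For a word $\beta$, we write $\partial^\beta$ for the corresponding composite.

We also fix sections $y_i$ of a positive power of $L$ on $\mathfrak Z$ that generate, on $Z$, the reduced ideal of the singular locus.

**Lemma 5.2.** *There is an integer $C$ such that, if $\sigma$ has size at most $e$, every monomial of degree $Ce$ in the $y_i$ can be written as*
$$\sum_{|\beta|\le Ce}b_\beta\,F^*(\partial^\beta\sigma),$$
*where the $b_\beta$ are global sections of order at least $-O(e)$.*

*Proof.* In this proof, *bounded* means of valuation at least $-O(e)$. Cover $F(Z)$ by finitely many affinoids $U$, each inside a cell. Given a smooth point of $U$, choose $\rho$ étale there. Then $\rho(U)$ lies in a closed polydisc of radius less than $1$.

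Let $f\in R$ represent $\sigma$, and let $g=ff'$ be its norm, with $f'\in R$. By 4.2, the Gauss valuation of $g$ on this polydisc is $O(e)$. So its dominant monomials have degree $O(e)$. Choose one, $T^\alpha$, of maximal degree. Then $(\partial/\partial T)^\alpha g$ has a strictly dominant constant term, and so has a bounded inverse.

On the preimage of the polydisc, choose a function $\Delta$, nonzero at the given point, such that the $\Delta\,\partial/\partial T_i$ are regular derivations. Expand $\Delta^{2|\alpha|}(\partial/\partial T)^\alpha(ff')$ by Leibniz's rule. This expresses $\Delta^{2|\alpha|}$ as a bounded combination of the $\partial^\beta\sigma$ with $|\beta|\le|\alpha|$.

Finitely many such $\Delta$ have no common zero on the smooth locus of $U$. Hence the monomials of a suitable degree $O(e)$ in the $y_i$ are bounded combinations of the $\partial^\beta\sigma$ on $U$.

Now pull back by $F$, which preserves the singular ideal. Choose a fixed admissible blow-up on which the $F^{-1}(U)$ are formal open sets. Multiply the $F^*(\partial^\beta\sigma)$ by $\pi^{O(e)}$ and by all suitable monomials in $\theta$, to obtain an integral family $\eta$ of a single degree $O(e)$.

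A monomial of degree $Ce$, multiplied by $\pi^{O(e)}$, is then a product of $m+1$ local members of $(\eta)$. For $C$ large, the cohomology groups in 2.2(2) are killed by a fixed power of $\pi$. That lemma gives the result. ∎

**5.3.** Let $Y\subsetneq Z$ be invariant, and let $\mathcal I$ be the ideal of its reduced closure in $\mathfrak Z$. Let $\mathfrak W$ be a fixed model finite over $\mathfrak Z$. Denote by $\mathcal A(n,\mu)$ the set of sections $\sigma$ of powers of $L$ on $W$ such that $\sigma w_n$ has order at least $\mu$ in cohomology with coefficients modulo $\mathcal I^{q^n}\mathcal O_{\mathfrak W}$. This condition is preserved by finite pullback, sums and multiplication by integral sections.

**Lemma 5.4.** *If $\sigma\in\mathcal A(n,\mu)$ with $n$ large and $|\beta|\le q^n/2$, then*
$$\partial^\beta\sigma\in\mathcal A\big(n-O(1),\ \mu-O(q^n)\big).$$
*If $F$ lifts to $W$ and $\sigma$ has degree $O(q^n)$, the same holds for $F^*(\partial^\beta\sigma)$.*

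*Proof.* Let $c$ be an integral class in $H^a(W,L^{-t})$ with $t\le q^n-O(1)$. By 3.2, $\sigma c$ has order at least $\mu-O(q^n)$ modulo $\mathcal I^{q^n}$. The identity
$$\partial(\sigma)c=\partial(\sigma c)-\sigma\,\partial(c)$$
gives the same bound for $(\partial^\beta\sigma)c$ modulo $\mathcal I^{q^n-|\beta|}$, by induction. Take for $c$ an integral multiple of $w_{n-O(1)}$. The last assertion follows from (2.4.1). ∎

**Proposition 5.5.** *Suppose that $Y$ is irreducible, that $\operatorname{cd}Y=a$, and that every proper invariant closed subset of $Y$ has $\operatorname{cd}<a$. There is a constant $\lambda$ with the following property. If $\sigma\in\mathcal A(n,\mu)$ is a section on $\mathfrak Z$ of size at most $e$, and $q^n\ge\lambda e$, then $\mu\le O(n^2q^n)$.*

*Proof.* Call a section *negligible* if it lies in $\mathcal A(n-O(1),\mu-O(q^n))$. We apply 5.4 three times, each time with $|\beta|=O(e)$. This is permitted if $\lambda$ is large.

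*Step 1.* By 5.2 and 5.4, $y^j$ is negligible, where $y$ is a nonzero $y_i$ and $j=O(e)$.

*Step 2.* Choose an irreducible closed subset $Z_1\supset Y$ of dimension $\dim Y+1$ on which $y\ne0$. To construct it, cut successively by sections that vanish on $Y$ but on no component of the divisor of $y$.

Let $W$ be the normalization of $Z_1$, and let $W'\subset W$ be a prime divisor mapping onto $Y$. Let $l$ be the order of $y$ along $W'$. Choose a derivation $\partial$ as in 5.1 that is generically transverse to $W'$. Then $\delta=(\partial^ly)|_{W'}$ is nonzero, and
$$\partial^{lj}(y^j)|_{W'}=\frac{(lj)!}{(l!)^j}\,\delta^j.$$
The coefficient has valuation $O(j)$. So $\delta^j$ is negligible on $W'$, where $\mathcal I$ vanishes.

*Step 3.* Let $\widetilde Y$ be the normalization of $Y$. Let $\delta_0$ be the norm of $\delta$ from the normalization of $W'$ to $\widetilde Y$. Its pullback is a multiple of $\delta$. Applying the trace, we find that $\delta_0^j$ is negligible on $\widetilde Y$.

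*Step 4.* The section $\delta_0^j$ has size $O(e)$. Apply 5.2 and 5.4 on $\widetilde Y$. All monomials of a suitable degree $O(e)$ in generators of its singular ideal are then negligible. The singular locus is invariant and has $\operatorname{cd}<a$. By 3.5 and 2.4,
$$\operatorname{ord}(w|_{\widetilde Y})\ge\mu-O(n^2q^n).$$
If $Y$ is a point, this inequality already follows from Step 3. The left side is a finite constant by 3.3. ∎

## 6. Density of periodic points

**Lemma 6.1.** *Some irreducible component $\Sigma$ of the special fibre meets $N$ and satisfies $\dim h(\Sigma)\ge m-a$.*

*Proof.* Choose $\Sigma$ meeting $N$ with $b=\dim h(\Sigma)$ maximal, and suppose that $e=m-b>a$. Let $\beta$ be the generic point of its image in the Stein factorization of $h$. Every component whose image contains $\beta$ meets $N$. So the local ring at $\beta$ is Artinian and the fibre has dimension $e$.

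Let $\ell_i$ be the length at $\beta$ of $H^i(\mathfrak Z/\pi,L^{-t})$. Then $\ell_{e+1}=0$ and $\ell_{e-1}=O(t^{e-1})$, while $\ell_e$ grows like $t^e$.

On the other hand, $H^e(\mathfrak Z,L^{-t})$ and $H^{e+1}(\mathfrak Z,L^{-t})$ are torsion. By the open mapping theorem they are killed by a power of $\pi$. So the Bockstein spectral sequence vanishes in degree $e$ at a finite page. The differentials up to that page are linear over sufficiently high $p$-power powers of functions, since these lift to the required precision. Hence $\ell_e\le\ell_{e-1}$, which is false for large $t$. ∎

**Lemma 6.2.** *Let $Y$ and $\mathcal I$ be as in 5.3. There are constants $d$ and $C_2$ with the following property. Fix $n_0\ge1$, $\kappa>0$ and $0<\gamma'<1$. For all large $D$, there is a $\sigma\in H^0(\mathfrak Z,L^d)$ of size at most $C_2D$ such that $\sigma w_{n_0}$ has order at least $\kappa D$ modulo $\mathcal I^j$, where $j=\lfloor D^{\gamma'}\rfloor$.*

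*Proof.* *The unknowns.* Take $\Sigma$ as in 6.1 and put $b=\dim h(\Sigma)$. Choose $b$ coordinates of $h$ that are algebraically independent on $\Sigma$, and a $\theta_i$ that is nonzero on $\Sigma$. For a fixed large $d_0$, lift the sections $\theta_i^{d_0}h^\alpha$, $|\alpha|\le D$, to $\mathfrak Z$. They span a free $\mathcal V$-module $\Lambda$ of rank $\binom{D+b}{b}$.

An element of $\Lambda\setminus\pi\Lambda$ vanishes on $\Sigma$ to order $O(D)$ at a fixed point of $N\cap\Sigma$. By the Artin–Rees lemma for $\pi$, an element of $\Lambda\setminus\pi^D\Lambda$ is therefore not a section of $J^{CD}L^{d_0}$, for a fixed $C$. So it has size $O(D)$.

*The equations.* Choose a section $y$ of a positive twist of $\mathcal I$ that vanishes on no component of the special fibre. Choose sections $\eta_1,\dots,\eta_a$ of a high power of $L$ such that $y,\eta$ cut the special fibre properly. If the power is high enough, Serre vanishing lifts an integral multiple $w'$ of $w_{n_0-1}$ to the hypercohomology of the twisted Koszul complex $K(\eta)$, placed in degrees $0,\dots,a$.

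Put $\mathcal Q=\mathcal O/(\eta)$ and $\mathcal Q_i=y^i\mathcal Q$. Up to twists, only finitely many pairs $\mathcal Q_{i+1}\subset\mathcal Q_i$ occur. So they have a common Artin–Rees constant $c$ for $J$. Let $\kappa'$ be a large integer, and put
$$l_i=\kappa'D+c(j-i),\qquad \mathcal C=\mathcal Q_j+\sum_{i<j}J^{l_i}\mathcal Q_i.$$

By the choice of $c$, the graded pieces of $\mathcal Q/\mathcal C$ are the sheaves $(\mathcal Q_i/\mathcal Q_{i+1})/J^{l_i}$. The sheaves $\mathcal Q_i/\mathcal Q_{i+1}$ are nonpositive twists of finitely many sheaves whose supports have Krull dimension at most $m-a$. The Hilbert functions of their $J$-adic graded modules give
$$\operatorname{length}H^0(\mathcal Q/\mathcal C\otimes L^{d_0})=O(jD^{m-a})=o(D^{b+1}).$$
This is less than the length of $\Lambda/\pi^D\Lambda$. Hence some $\sigma_0\in\Lambda\setminus\pi^D\Lambda$ lies locally in $(\eta)+\mathcal I^j+J^{\kappa'D}$.

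*Conclusion.* By 2.2(1), $\sigma_0^{m+1}w'$ vanishes in cohomology modulo $\mathcal I^j+J^{\kappa'D}$. Pull back by the model $\phi$ of $F$ from 2.4. It maps a fixed power of $J$ into $(\pi)$.

The $\pi$-torsion of $\mathcal O/\phi^*\mathcal I^j$ is killed by $\pi^{O(j)}$, since the associated graded algebra has bounded torsion. It follows that $F^*(\sigma_0^{m+1})w_{n_0}$ has order at least $\kappa'D/C'-O(j)$ modulo $\mathcal I^j$, with $C'$ fixed.

Take for $\sigma$ a fixed integral multiple of $F^*(\sigma_0^{m+1})$. By 4.2, its size is $O(D)$, with a constant independent of $n_0$, $\kappa$ and $\gamma'$. ∎

**Proposition 6.3.** *If the points of $\bigcap_nF^n(Z)$ are Zariski dense in $Z$, then every proper invariant closed subset has $\operatorname{cd}<a$.*

*Proof.* Suppose not. Among the proper closed subsets with $\operatorname{cd}=a$ that are invariant under a power of $F$, choose a minimal one $Y$. Each of its components is eventually mapped into a component invariant under a power of $F$. So $Y$ is irreducible by 3.3(2). Replacing $F$ by a power, we are in the situation of 5.5.

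Take $d,C_2$ from 6.2, then $C_1,\gamma$ from 4.5, and $\lambda$ from 5.5. Choose
$$q^{n_0}\ge\lambda C_1,\qquad\gamma<\gamma'<1,\qquad\kappa=C_1C_2+1.$$
For large $D$, apply 4.5 to the section given by 6.2. We obtain an $n$ with $q^n=O(D^\gamma)$ and a normalized pullback $\sigma'$ of size at most $C_1q^n$.

We have $j\ge q^{n+n_0}$. By (2.4.1), $\sigma'\in\mathcal A(n+n_0,\mu)$ with
$$\mu=\kappa D-C_1C_2D-O(q^n+nj)=D-o(D).$$
But 5.5 gives $\mu\le O(D^\gamma\log^2D)$, a contradiction. ∎

**6.4. Proof of 1.5.** Let $Z$ be the closure of $S$. Since $F(S)=S$, the map $F$ permutes its irreducible components. After passing to a power, we may assume that $Z$ is irreducible of positive dimension.

The smooth points of $Z$ lying in $S$ lift uniquely to the normalization $\widetilde Z$. Their lifts are dense and lie in $\bigcap_nF^n(\widetilde Z)$. By 3.4, the preimage in $\widetilde Z$ of the closure of the periodic points has cohomological dimension $\operatorname{cd}\widetilde Z$. By 6.3, it is all of $\widetilde Z$. ∎

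**Corollary 6.5.** *If $q$ is a power of $p$, Theorem 1.5 remains true when 2.3(c) is replaced by the following condition: $F^*L=L^q\otimes\exp(u)$ in $\operatorname{Pic}(M)\otimes\mathbb Q$, for some $u\in H^1(M,\mathcal O)$.*

*Proof.* By compactness, $H^1(M,\mathcal O)=H\oplus H'$, where $H$ is finite-dimensional and $F^*-q$ is nilpotent on $H$ and bijective on $H'$. Replace $L$ by a power twisted by an exponential that is trivial modulo $\pi$. We may then assume $u\in H$.

The inclusion of $H$ defines an $H^\vee$-torsor over $M$, on which $u$ vanishes. The map $F$ lifts to the torsor, with linear part the transpose $T$ of $F^*|_H$. Choose a lattice $\Lambda\subset H^\vee$ with $T\Lambda\subset\pi\Lambda$. Scale it so that a cocycle of the torsor and the translation parts of the lift take values in $\pi\Lambda$.

The resulting polydisc bundle is a polarized system, after replacing $L$ by a power. Its special fibre is the product of that of $\mathfrak M$ with an affine space. The lift of $F$ is an open immersion with the same fixed schemes.

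For $x\in S$, the images of the fibres over $F^{-n}x$ are nested and shrink to one point above $x$. These points form a set mapped onto itself. Apply 1.5 to it and project to $M$. ∎

## 7. A proper family of isocrystals

**7.1.** Let $X$ be smooth, projective and geometrically connected over $\mathbb F_q$, of positive dimension, and put $\mathrm W=\mathrm W(\mathbb F_q)$. We enlarge $\mathbb F_q$ when needed.

For a $p$-adically complete $\mathrm W$-algebra $B$, a *$B$-crystal* is a finitely presented crystal on $(X\otimes B/p)/B$. Let $K$ be finite over $\mathrm W(k)[1/p]$, with $k\supset\mathbb F_q$ perfect. An *isocrystal* is a $\mathcal V$-crystal up to isogeny. We allow finite extensions of $K$, and irreducible means absolutely irreducible.

On the generic fibres of local liftings of $X$, an isocrystal is a vector bundle with connection. Convergent isocrystals form a full subcategory stable under subquotients.

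The $q$-Frobenius of $X$ induces a $K$-linear functor $F^*$. By Berthelot's Frobenius descent ([Be] 2.3, 4.1), it is fully faithful and preserves irreducibility. On convergent isocrystals it is an equivalence, and it commutes with smooth proper direct images ([Xu] 1.5, 1.6 and §6).

**7.2.** Let $\Gamma$ be a smooth projective geometrically connected curve over $\mathbb F_q$, with a lifting over $\mathrm W$. Let $\mathbf M_r=Q/\!/G$ be the moduli scheme of semistable connections of rank $r$ and degree $0$ on the lifting [Si2, La].

The characteristic polynomial of the $p$-curvature gives a proper map on the moduli scheme in characteristic $p$ [La]. Suitable $p$-power powers of its coordinates define a proper map $h$ on the special fibre of $\mathbf M_r$. Let $\Omega_r$ be the tube of $h^{-1}(0)$, and put $\omega=p^{-1/(p-1)}$. We use the following results of Abe and Yu ([AY] 6.2.1, 6.4.4, 7.1.1 and §7.3).

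- The tube $\Omega_r$ is the locus of radius of convergence greater than $\omega$. For $\alpha>\omega$, the locus of radius at least $\alpha$ is quasi-compact.
- Frobenius pullback of families induces an étale map $F:\Omega_r\to\Omega_r$, which replaces the radius by its $q$-th root.
- At a fixed point of $F^n$, the tangent map does not have the eigenvalue $1$.

By 7.1, $F$ is injective on points, so it is an open immersion on every quasi-compact open set.

**Proposition 7.3.** *There is a quasi-compact open set $M$, with $F(\Omega_r)\subset M\subset\Omega_r$, that satisfies the hypotheses of 6.5.*

*Proof.* Adjoin the functions $h_i^{pl}/p$ to the completion of $\mathbf M_r$, and call the result $\mathfrak M$. These functions are well defined modulo $p$. They give a proper map from the special fibre to an affine space. Since $F(\Omega_r)$ lies in a quasi-compact subset of $\Omega_r$, it specializes into the zero fibre when $l$ is large. It remains to find the polarization.

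Let $Q'$ be obtained from $Q$ by adjoining the same functions, and let $\mathcal E$ be the universal connection. For a class $c$ in $K_0$ of the curve, put $\lambda_{\mathcal E}(c)=\det R\Gamma(\mathcal E\otimes c)$. The GIT polarization $L$ pulls back to $\lambda_{\mathcal E}(c)$ for some $c$ with $\chi(c)=0$.

On the completion $\widehat{Q'}$, the family $\mathcal E$ is a crystal, so $F^*\mathcal E$ is defined integrally. Modulo $p$, the projection formula gives
$$\lambda_{F^*\mathcal E}(c)=\lambda_{\mathcal E}(F_*c).$$
The class $F_*c-qc$ has rank and degree zero, so it is torsion in $K_0(\Gamma)$. Thus a power of $\lambda_{F^*\mathcal E}(c)\otimes\lambda_{\mathcal E}(c)^{-q}$ is equivariantly trivial modulo $p$. A further power is the exponential of an equivariant class in $H^1(\widehat{Q'},\mathcal O)$.

For a finitely generated $G$-algebra $A$, each $H^i(G,A)$ is finite over $A^G$ ([vdK] 10.5). For $i>0$ it is therefore killed by a power of $p$. So after completing and inverting $p$, the equivariant cohomology of $\mathcal O$ is that of $M$, also locally on $M$. The class and the isomorphism therefore descend to $M$. ∎

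**7.4.** Fix $r$ and a polarization of $X$. Consider the Gieseker semistable connections on $X$ of rank at most $r$ with the reduced Hilbert polynomial of $\mathcal O_X$. They form a bounded family [La]. So each is locally free outside a hypersurface section of some fixed degree $d_0$.

Choose rational points $x_1,\dots,x_l$ that do not all lie on a hypersurface section of degree $2d_0$. Choose a smooth geometrically connected curve $\Gamma\subset X$ through them such that
$$H^0(X,\operatorname{Sym}^i\Omega_X^1)\to H^0(\Gamma,\omega_\Gamma^i)$$
is injective for $i\le r$. Bertini's theorem, with finitely many prescribed points and tangent directions, provides such a curve.

Let $B$ be a $\mathrm W$-algebra in which $p$ is nilpotent. A *stable pair* over $B$ is a $B$-flat $B$-crystal $\mathcal E$ with a map $\alpha:\bigoplus_i\mathcal E_{x_i}\to B^{rl}$, subject to two conditions on geometric fibres.

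- The connection has rank $r$ and belongs to the family above.
- No nonzero subconnection with the same reduced Hilbert polynomial is killed by $\alpha$.

This is a variant of the framed modules in ([HL] 4.B).

**Proposition 7.5.** *Stable pairs are represented by a noetherian formal scheme $\mathfrak P_r$, formally of finite type over $\mathrm W$, whose reduced subscheme is proper.*

*Proof.* First work in characteristic $p$, with all integrable connections. The maps $\alpha$ form an affine scheme over Simpson's parameter scheme [Si2, La]. We take the GIT quotient for the determinant character, relative to the moduli scheme of connections.

A one-parameter subgroup with a limit gives a filtration by subconnections with the same reduced Hilbert polynomial, whose steps of positive weight are killed by $\alpha$. By the Hilbert–Mumford criterion, semistability and stability both amount to the condition in 7.4.

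Stable pairs have no automorphisms, even infinitesimal ones: for an automorphism $\varphi$, the image of $\varphi-1$ is killed by $\alpha$. So the quotient is a fine moduli scheme, projective over the moduli scheme of connections. By [La], it is proper over the Hitchin base. Let $P_0$ be its reduced nilpotent fibre.

We thicken $P_0$ by Schlessinger's method, using two standard facts. Stable pairs glue along fibre products of rings in which one map is a nilpotent surjection. Their deformations and obstructions with values in a module $I$ are the groups $T^i(I)=H^i(\mathcal T\otimes^LI)$, $i=1,2$. Here $\mathcal T$ is the fibre of the map
$$R\Gamma_{\rm dR}(X,R\mathcal End\,\mathcal E)\to\bigoplus_iR\mathrm{Hom}(Lx_i^*\mathcal E,B^{rl})$$
given by $\alpha$, and it is a perfect complex.

Let $\operatorname{Spec}B_0\subset P_0$ be open. An *$n$-thickening* consists of a ring $B$, an ideal $\mathfrak b\ni p$ with $\mathfrak b^{n+1}=0$, and a stable pair over $B$ induced modulo $\mathfrak b$ from $B_0$. We construct by induction an initial $n$-thickening $B_n$, of finite type and with quotient $B_0$.

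For a $B_0$-module $I$, let $G(I)$ classify the square-zero extensions of $B_n$ by $I$ together with a lift of the pair. There is an exact sequence
$$0\to\operatorname{Der}_{\rm W}(B_n,I)\to T^1(I)\to G(I)\to\operatorname{Exal}_{\rm W}(B_n,I)\to T^2(I).$$
The first map is injective by the universal property of $B_n$. So these objects have no automorphisms, and gluing shows that $G$ is left exact. The sequence shows that $G$ commutes with products and filtered colimits. Hence $G=\operatorname{Hom}(I_n,-)$ for a finite module $I_n$.

Let $B_{n+1}$ be the universal extension. Its quotient by $\mathfrak b^{n+1}$ is an $n$-thickening, so it is the trivial extension of $B_n$ with its pair. Universality gives $I_n=\mathfrak b^{n+1}$.

For any $(n+1)$-thickening $B$, apply the universal property to $B_n\times_{B/\mathfrak b^{n+1}}B$. This shows that $B_{n+1}$ is initial. The ring $\varprojlim B_n$ is thus noetherian and adic, and these rings glue. ∎

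Let $P_r$ be the generic fibre of $\mathfrak P_r$. It is partially proper and carries a locally free family $\mathcal E$ of isocrystals $E_s$. Restriction to $\Gamma$, followed by semisimplification, defines a map $c:P_r\to\Omega_r$.

By Shiho's theorems ([Sh] 1.16, 1.19, recalled in [Xu] §3), the cohomology of such a family along a smooth proper morphism is a perfect complex compatible with base change.

**Proposition 7.6.**

1. *Every irreducible isocrystal of rank $r$ is some $E_s$.*
2. *The map $c$ is proper.*
3. *The reducible $E_s$ form a closed analytic subset, defined over $\mathrm W[1/p]$.*
4. *If $E_s$ is irreducible and $c(s)$ is periodic, then $E_s$ is defined over a finite extension of $\mathbb Q_p$ and $F^{n*}E_s\simeq E_s$ for some $n\ge1$.*

*Proof.* (1) Choose a reflexive lattice. Its reduction is torsion-free. The crystalline Chern classes of the reduction of a $p$-torsion-free coherent crystal vanish ([Bh] 5.6 and its corollary). So the reduction has the reduced Hilbert polynomial of $\mathcal O_X$.

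Run Langton's procedure ([HL] 2.B.1) with subconnections, as in [ES]. It uses only elementary modifications of the lattice. If it did not stop, it would give compatible flat quotients modulo all powers of $\pi$, of rank strictly between $0$ and $r$. This contradicts irreducibility.

So there is a lattice with semistable reduction. Let $\alpha$ be a split injection on the sum of the fibres at those $x_i$ where the lattice is locally free, and zero on the others. The choice of the $x_i$ makes this pair stable.

(2) Since $P_r$ is partially proper, it suffices to show that $c$ is quasi-compact. The lattice attached to $s$ is locally free at the generic point of $\Gamma$. There, any two lattices have bases that differ by constant scalars. So the characteristic polynomial of the $p$-curvature modulo $p$ is independent of the lattice.

By the injectivity in 7.4, a bound $|h(c(s))|\le\rho<1$ gives a bound of the same kind for the Hitchin coordinates on $X$. Together with $p$, these coordinates generate an ideal of definition of $\mathfrak P_r$. This proves quasi-compactness.

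(3) For $0<r'<r$, consider the triples $(s,s',z)\in P_r\times P_{r'}\times\Omega_{r-r'}$ with
$$c(s)=c(s')\oplus z\quad\text{and}\quad\operatorname{Hom}(E_{s'},E_s)\ne0.$$
The second condition is closed, by semicontinuity. The direct sum map on moduli spaces is finite in characteristic zero, and summands of points of $\Omega_r$ again have radius greater than $\omega$. So by (2), this space of triples is proper over $P_r$. By (1), the union of the images is the reducible locus.

(4) By 7.2, $z=c(s)$ is an isolated fixed point of some $F^n$, so it is algebraic over $\mathbb Q_p$. Let $P_z$ be the fibre of $c$, which is proper, and let $x$ be a lifting of $x_1$. On the generic fibre of each local lifting of $X$, put
$$E^\natural=\operatorname{pr}_*\mathcal Hom(\mathcal E_x,\mathcal E),$$
the direct image being taken along $P_z$.

This sheaf and the higher direct images are coherent and carry connections. They are therefore locally free and commute with base change. They also inherit gluing isomorphisms.

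The fibre of $E^\natural$ at $x$ contains the identity. So for each $t\in P_z$, the horizontal evaluation map $(E^\natural)^r\to E_t$ is surjective at $x$, and hence everywhere. Since $E^\natural$ has finite length, only finitely many irreducible isocrystals $E_1,\dots,E_e$ occur at the $\overline{\mathbb Q}_p$-points of $P_z$.

The reducible locus and the closed sets $\{\operatorname{Hom}(E_i,E_t)\ne0\}$ cover $P_z$, and still do so over $K$. Thus $E_s$ is one of the $E_i$. By (1) and 7.1, $F^{n*}$ permutes the $E_i$. ∎

We call a subset of a rigid space *constructible* if it is Zariski constructible on each member of an admissible affinoid covering.

**Theorem 7.7.** *Let $E$ be an irreducible convergent isocrystal of rank $r$. Let $\mathcal B\subset P_{r,K}$ be a constructible set that contains, for each $n\in\mathbb Z$, a point $s_n$ with $E_{s_n}\simeq F^{n*}E$. Then $\mathcal B$ contains a point $s$ such that $E_s$ is irreducible, Frobenius-periodic and defined over a finite extension of $\mathbb Q_p$.*

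*Proof.* By 7.6(3), we may remove the reducible locus from $\mathcal B$. The set $S=\{c(s_n)\}$ satisfies $F(S)=S$, so it lies in $M$. Let $T$ be the closure of the $s_n$ in $c^{-1}(M)$. By properness, $c(T)$ is the closure of $S$.

The set $\mathcal B\cap T$ is constructible and dense in $T$. Closures of constructible sets commute with restriction to affinoids, so its complement lies in a nowhere dense closed subset of $T$. By semicontinuity of fibre dimension, $c(\mathcal B\cap T)$ contains a dense open subset of $c(T)$.

By 6.5 and 7.3, this open set contains a periodic point. We conclude by 7.6(4). ∎

## 8. Higher direct images of a semisimple isocrystal

**8.1.** Let $E$ be an irreducible isocrystal on $X$, defined over a finite extension of $\mathbb Q_p$, with $F^{n*}E\simeq E$. By Dwork's trick it underlies a convergent $F$-isocrystal over a finite field, which is overconvergent because $X$ is proper. Fix $\iota:\overline{\mathbb Q}_p\simeq\mathbb C$. We use the following results on weights (see also [Ke2] §10).

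- After a constant twist, $E$ is $\iota$-pure [Ab, AE].
- On a smooth proper variety, $H^i$ of a pure $F$-isocrystal of weight $w$ is pure of weight $w+i$ [Ke1].
- The isocrystal underlying a pure overconvergent $F$-isocrystal is semisimple ([AC] 4.3.1).
- Hard Lefschetz holds for pure $F$-isocrystals on smooth projective varieties [Ca].

Inverse images of $E$ are therefore pure. By base change ([Xu] §5), so are their smooth proper higher direct images. On a smooth projective base, all of these are semisimple.

**Proposition 8.2.** *Let $g:X'\to X$ be a morphism and $f:X'\to Y$ a smooth morphism of smooth projective $\mathbb F_q$-varieties, where $Y$ is a curve. Let $E$ be a semisimple convergent isocrystal on $X$ with coefficients in $K$. Then each $R^if_*g^*E$ is semisimple, and $H^*(X,E)$ satisfies hard Lefschetz.*

*Proof.* Both assertions are insensitive to finite extensions of $K$, so we may assume that $E$ is irreducible, of rank $r$. Lift $Y$ over $\mathrm W$. Let $\mathcal B\subset P_{r,K}$ be the set of $s$ for which the Gauss–Manin connection $R^if_*g^*E_s$ on the lifted curve is not semisimple.

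This set is constructible. Over an affinoid of parameters, Shiho's theorems give a perfect complex compatible with base change. By GAGA, its cohomology sheaves are algebraic families of connections on the lifted curve. After a finite stratification, they are flat and commute with specialization. In such a family, subconnections are parametrized by projective schemes and splitting is a constructible condition. So semisimplicity is constructible.

Suppose that $R^if_*g^*E$ is not semisimple. By 7.1, the same is true with $F^{n*}E$ in place of $E$, for every $n\in\mathbb Z$. By 7.6(1) and 7.7, $\mathcal B$ contains an irreducible periodic isocrystal defined over a finite extension of $\mathbb Q_p$. This contradicts 8.1.

The failure of hard Lefschetz is also constructible, since it is a rank condition on a map of perfect complexes. It is invariant under Frobenius, which induces an isomorphism on cohomology and multiplies $\eta$ by $q$. The same argument applies. ∎

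**Lemma 8.3.** *Let $Y$ be smooth, projective and connected, and let $\Gamma\subset Y$ be a curve obtained by successive smooth hyperplane sections. A convergent isocrystal $V$ on $Y$ is semisimple if $V|_\Gamma$ is.*

*Proof.* Let $U$ be the complement of a smooth hyperplane section in a smooth projective variety of dimension $n\ge2$. On a dagger lifting of the affine variety $U$, a vector bundle has compactly supported cohomology only in degree $n$. Indeed, a finite flat projection reduces this to the structure sheaf of a polydisc.

Applying this to the de Rham complex gives $H^0_{{\rm rig},c}(U,V')=H^1_{{\rm rig},c}(U,V')=0$ for every overconvergent isocrystal $V'$. By the localization sequence and induction, restriction from $Y$ to $\Gamma$ is fully faithful. So for any subobject of $V$, a retraction over $\Gamma$ extends to $Y$. ∎

**8.4. Proof of 1.3.** After a finite extension of $k$, we may assume that the varieties are geometrically connected. The cases in which $X$ or the base is a point are immediate for assertions (1) and (2).

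By 8.2, with $f$ the identity of a curve, the restriction of $g^*E$ to a curve in $X'$ as in 8.3 is semisimple. This proves (1).

The sheaf $R^if_*E$ is a convergent isocrystal whose formation commutes with base change ([Xu] 1.9 and §5). By 8.2, its restriction to such a curve in $Y$ is semisimple. Now 8.3 proves (2).

Choose a point of $Y$ defined over a finite field. By (1), $E$ is semisimple on the fibre. By 8.2, the map $\eta^i$ is an isomorphism at this point, and hence on $Y$. The decomposition of $Rf_*E$ follows from Deligne's criterion [De1]. ∎
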